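\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\ess}{\mathrm{ess}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\norm}[1]{\| #1 \|}
\newcommand{\ip}[2]{\langle #1,#2 \rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ass}{Assumption}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title[Spectrum of compact pseudo-hyperbolic manifolds]
{The spectrum of the Laplacian on compact anti-de~Sitter and pseudo-hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a compact quotient of anti-de Sitter space, or of any non-Riemannian
pseudo-hyperbolic space, of dimension $2n+1\geq4$. We prove that the essential
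spectrum of the Laplacian on $M$ contains the half-line $(-\infty,-n^2]$, and we
determine the spectrum outside the interval $(-n^2,0]$. This answers a question
raised by Mehdi and Olbrich for standard quotients, and it does not require $M$ to
be standard. In dimension three the same holds for generic $M$, and we give examples
with absolutely continuous spectrum. The proof uses a high frequency localization
which commutes exactly with the Laplacian.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

Let $p>q\geq1$, and equip $V=\R^{p+q+1}$ with the bilinear form
\[
b(x,y)=x_0y_0+\dots+x_qy_q-x_{q+1}y_{q+1}-\dots-x_{p+q}y_{p+q}.
\]
On the \textit{pseudo-hyperbolic space}
\[
X=\{x\in V\mid b(x,x)=1\},
\]
the form $-b$ induces a metric of signature $(p,q)$ and curvature $-1$. The case
$q=1$ is anti-de Sitter space. We put $n=(p+q-1)/2$, so that $\dim X=2n+1$.
Let $\Gamma$ be a subgroup of $G=\mathrm{O}(b)$ acting freely and properly
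discontinuously on $X$, and let $M=\Gamma\backslash X$. The Laplacian
$P=\mathrm{div}\,\mathrm{grad}$ is not elliptic. It is real and symmetric on
$C_0^\infty(M)$, so it has self-adjoint extensions in $L^2(M)$, and $A$ will denote
any one of them. We compare the spectrum of $A$ with
\[
\Sigma=(-\infty,-n^2]\cup\{\ell(\ell-2n)\mid \ell\in\Z,\ \ell>n\},
\]
where we keep only the integers $\ell\equiv q-1\pmod 2$ if $-I\in\Gamma$. This is the
spectrum of the Laplacian on $X$, or on $X/\{\pm I\}$ if $-I\in\Gamma$.

Our main interest is in compact $M$, but we use only two consequences of compactness.
For $g\in G$, let $s(g)\geq1$ be the $(q+1)$-th largest singular value of $g$.

\begin{ass}\label{ass-sum}
There is an integer $N\geq1$ with $\sum_{\gamma\in\Gamma}s(\gamma)^{-N}<\infty$.
\end{ass}

If $s(g)>1$, let $E(g)$ be the sum of the eigenspaces of $gg^T$ with eigenvalues
greater than one. It is a maximal isotropic subspace of $V$, of dimension $q+1$.
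Let $\Lambda$ be the set of limits of $E(\gamma_i)$ along sequences of distinct
elements of $\Gamma$. It is a compact subset of the Grassmannian. By a
\textit{null plane} we mean a two-dimensional isotropic subspace of $V$.

\begin{ass}\label{ass-plane}
Some null plane is contained in no element of $\Lambda$.
\end{ass}

\begin{thm}\label{thm-main}
Let $\dim M\geq4$. Suppose that $M$ is compact or, more generally, that
Assumptions~\ref{ass-sum} and \ref{ass-plane} hold. Then
\[
\Sigma\subset\sigma_\ess(A)\subset\sigma(A)\subset\Sigma\cup(-n^2,0].
\]
Every positive element of $\Sigma$ is an eigenvalue of $A$ of infinite multiplicity.
\end{thm}

Dimension three is exceptional. Let $\Pi$ be the fundamental group of a closed
oriented surface of genus at least two. Let $j,\rho:\Pi\to\PSL_2(\R)$ be
homomorphisms such that $j$ is discrete and injective, and
\begin{equation}\label{eq-dom}
\norm{\rho(\gamma)}\leq C\norm{j(\gamma)}^{L},\quad\gamma\in\Pi,
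\end{equation}
with some $L<1$. The quotient $M_{j,\rho}$ of $\PSL_2(\R)=X/\{\pm I\}$ by the action
$x\mapsto j(\gamma)x\rho(\gamma)^{-1}$ is a closed anti-de Sitter 3-manifold, and up
to finite covers all such manifolds arise in this way \cite{Kl,KR,GK}. If $\rho$ has
finite image, then $M_{j,\rho}$ is finitely covered by the unit tangent bundle of a
closed hyperbolic surface, and it is classical that the spectrum is a discrete
subset of $\R$. This happens in no other case.

\begin{thm}\label{thm-three}
Let $M=M_{j,\rho}$, where $\rho$ has infinite image. Let $\Delta\leq0$ be the
Laplacian of the hyperbolic surface $S=j(\ker\rho)\backslash\HH^2$.
\begin{enumerate}
\item[(i)] $\sigma(A)\cap(0,\infty)=\{\ell(\ell-2)\mid\ell=4,6,8,\dots\}$, and all
these numbers are eigenvalues of infinite multiplicity.
\item[(ii)] $\sigma(4\Delta)\subset\sigma_\ess(A)$. In particular, $\sigma(A)$ is not
a discrete set, and it contains $(-\infty,-1]$ if $\rho$ is injective.
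\item[(iii)] Suppose
$\rho(\gamma)=\bigl(\begin{smallmatrix}1&m(\gamma)\\0&1\end{smallmatrix}\bigr)$ with
a surjective homomorphism $m:\Pi\to\Z$. Then the absolutely continuous spectrum of
$A$ contains an interval $[-\varepsilon,0]$, $\varepsilon>0$, and the
$L^2$-eigenfunctions of $P$ do not span $L^2(M)$.
\end{enumerate}
\end{thm}

The injective representations $\rho$ form a dense $G_\delta$ set \cite{DK}. The
manifolds in (iii) are among those constructed by Goldman \cite{Go}.

The spectral theory of pseudo-Riemannian locally symmetric spaces was proposed by
Kobayashi in the 1990s; see \cite{KK2,MO} for the history. Kassel and Kobayashi
\cite{KK1} used Poincar\'e series to obtain eigenvalues $\ell(\ell-2n)$ with $\ell$
large, under a quantitative properness condition called sharpness. Kannaka \cite{Ka}
proved that in dimension three their multiplicities tend to infinity with $\ell$.
More is known for compact \textit{standard} quotients, where $\Gamma$ is a lattice
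in a reductive subgroup acting properly on $X$. These exist for $(p,q)=(2m,1)$,
$(4m,3)$ and $(8,7)$. On them $P$ is essentially self-adjoint and has an orthonormal
basis of eigenfunctions, by Kassel--Kobayashi \cite{KK2} and Mehdi--Olbrich \cite{MO}.

The closest earlier result is statement (F) in the introduction of \cite{MO}, on
standard anti-de Sitter manifolds with $\Gamma\subset\mathrm{U}(1,n)$ torsion free.
It says that the eigenvalues consist of the numbers $\ell(\ell-2n)$, $\ell>n$, each
of infinite multiplicity, a finite set, and an unbounded set
$B_-\subset(-\infty,1-n^2)$. For $n\geq2$, Mehdi and Olbrich leave open whether $B_-$
has accumulation points or contains eigenvalues of infinite multiplicity, and they
suggest that the essential spectrum may be unbounded below. Theorem~\ref{thm-main}
confirms this, and shows that \emph{$B_-$ is dense in $(-\infty,-n^2]$}. For
nonstandard compact quotients we know of no earlier result on the spectrum below
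$-n^2$; for certain noncompact incomplete 3-manifolds, see \cite{DGM}. Compact
locally symmetric spaces with continuous spectrum were found in \cite{MO},
statement (G). They are modelled on the product $\PSL_2(\R)\times\PSL_2(\R)$, whereas
the examples in Theorem~\ref{thm-three}~(iii) have constant curvature.

We do not determine the spectrum in $(-n^2,0]$. This part depends on $\Gamma$: a
standard anti-de Sitter manifold fibers over a complex hyperbolic manifold and
inherits its small eigenvalues. Nor do we determine the spectral type for general
nonstandard quotients.

To prove $\Sigma\subset\sigma_\ess(A)$ we transplant approximate eigenfunctions from
$X$ to $M$. In Riemannian geometry this is done with large embedded balls (see, e.g.,
\cite{Do}), which a compact manifold does not have. We use instead an isometry of $X$
to move a function to high frequency, where its $\Gamma$-translates overlap in $X$
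but are almost orthogonal. For this we must first remove low frequencies without
spoiling the eigenvalue equation. This step resembles a device of Nakamura and Taira
\cite[\S2.3]{NT}. They build their microlocal observable by functional calculus
rather than by quantizing a symbol, so that it commutes exactly with the spatial
Laplacian. Our cut-off is a function of a null Killing field, and it commutes exactly
with $P$. Assumption~\ref{ass-plane} is loosely analogous to their nontrapping condition.

Theorems~\ref{thm-main} and \ref{thm-three} are proved in Sections~\ref{sec-main} and
\ref{sec-three}. Appendix~\ref{app-compact} derives the two assumptions from
compactness, using a theorem of Kassel and Tholozan \cite{KT}.
Appendix~\ref{app-ibp} contains an integration by parts.

\section{Proof of Theorem~\ref{thm-main}}\label{sec-main}

We write $x\cdot y$ and $|x|$ for the Euclidean product and norm on $V$, and $J$ for
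the orthogonal involution with $b(x,y)=x\cdot Jy$. The group $G$ acts on functions by
$(g\varphi)(x)=\varphi(g^{-1}x)$. The map
\[
\Theta:C_0^\infty(X)\to C_0^\infty(M),\qquad
\Theta\varphi=\sum_{\gamma\in\Gamma}\gamma\varphi,
\]
is surjective, commutes with $P$, and satisfies
\begin{equation}\label{eq-unfold}
\ip{\Theta\varphi}{\Theta\psi}_{L^2(M)}
=\int_X\varphi\,\overline{\Theta\psi}
=\sum_{\gamma\in\Gamma}\ip{\gamma\varphi}{\psi}_{L^2(X)}.
\end{equation}
We call $\lambda\in\R$ an \textit{approximate eigenvalue} on a quotient $Y$ of $X$ if
$\norm{(P-\lambda)u}/\norm{u}$ takes arbitrarily small values with
$u\in C_0^\infty(Y)\setminus\{0\}$. All lemmas of this section except
Lemma~\ref{lem-generic} also apply when $\dim X=3$.

\subsection{The first reduction}

The following lemma, proved in Appendix~\ref{app-compact}, allows us to forget
compactness.

\begin{lem}\label{lem-compact}
If $M$ is compact, then Assumptions~\ref{ass-sum} and \ref{ass-plane} hold.
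\end{lem}

We record two inequalities. Let $s(g)>1$. Then $|g^{-1}e|\leq s(g)^{-1}|e|$ for
$e\in E(g)$. Since $b(x,e)=b(g^{-1}x,g^{-1}e)$, we obtain
\begin{equation}\label{eq-sing}
|b(x,e)|\leq s(g)^{-1}|g^{-1}x|\,|e|,\qquad x\in V,\ e\in E(g).
\end{equation}
The form $b$ is negative definite on the orthogonal complement of $E(g)\oplus JE(g)$.
Hence $b(x,x)\leq2b(x,e)$, where $e$ is the Euclidean projection of $x$ to $E(g)$.
With \eqref{eq-sing} this gives
\begin{equation}\label{eq-proper}
s(g)\leq2\,|x|\,|g^{-1}x|,\qquad x\in X.
\end{equation}
This also holds if $s(g)=1$, because $|x|\geq1$ on $X$.

\subsection{Remarks on the model space}

Write $x=(\omega\cosh\tau,\omega'\sinh\tau)$ with $\omega\in S^q$,
$\omega'\in S^{p-1}$ and $\tau\geq0$. This identifies $X$ with $S^q\times\HH^p$ as a
manifold. The volume density is $\cosh^q\tau\,\sinh^{p-1}\tau$, and
\[
P=\partial_\tau^2+\bigl((p-1)\coth\tau+q\tanh\tau\bigr)\partial_\tau
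+\frac{\Delta_{S^{p-1}}}{\sinh^2\tau}-\frac{\Delta_{S^q}}{\cosh^2\tau}.
\]
Let $\mathcal{C}_{k,l}$ be the space of functions in $C_0^\infty(X)$ which are
spherical harmonics of degree $k$ in $\omega$ and of degree $l$ in $\omega'$. The
element $-I$ acts on it by $(-1)^{k+l}$. The next lemma is classical; compare \cite{St}.

\begin{lem}\label{lem-model}
In the $L^2$-closure of $\mathcal{C}_{k,l}$, the operator $P$ is essentially
self-adjoint on $\mathcal{C}_{k,l}$. The spectrum of its closure $P_{k,l}$ consists
of $(-\infty,-n^2]$ and the finitely many numbers $\ell(\ell-2n)$ with
\[
\ell=k-l+q-1-2i>n,\qquad i=0,1,2,\dots.
\]
If $\varphi\in\mathcal{C}_{k,l}$ is supported in $\{\tau\leq\tau_0\}$, then
$\cosh\bigl(t\sqrt{P_{k,l}+n^2}\bigr)\varphi$ is smooth on $\R\times X$ and
supported in $\{\tau\leq\tau_0+|t|\}$.
\end{lem}

\begin{proof}
On $\mathcal{C}_{k,l}$, the operator $P$ is the Laplacian of the complete manifold
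$\HH^p$ with the weight $\cosh^q\tau$, plus the bounded potential
$k(k+q-1)\cosh^{-2}\tau$. This gives the first and last assertions \cite{Ch}.
Conjugation by $\sinh^l\tau\,\cosh^k\tau$ turns $P+n^2$ into the Jacobi operator
\[
\partial_\tau^2+\bigl((2\alpha+1)\coth\tau+(2\beta+1)\tanh\tau\bigr)\partial_\tau
+(\alpha+\beta+1)^2
\]
on even functions of $\tau$, where $\alpha=l+\frac p2-1$ and $\beta=k+\frac{q-1}2$.
Its spectrum consists of $(-\infty,0]$ and the squares of the positive numbers
$\beta-\alpha-1-2i$, $i=0,1,\dots$; see \cite[\S2]{Ko}.
\end{proof}

Taking $l=0$, and $k=0$ or $k=\ell-q+1$, we see that every point of $\Sigma$ is an
approximate eigenvalue on $(\Gamma\cap\{\pm I\})\backslash X$.

\subsection{The null Killing field and the overlap estimate}

Suppose Assumption~\ref{ass-sum}, and fix a null plane $W$ contained in no element
of $\Lambda$. Put $W'=JW$, and let $V=W\oplus U\oplus W'$ be the corresponding
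Euclidean orthogonal decomposition. We write $\pr$ for the projection to $W$. For
$0<h\leq1$, define $a_h\in G$ by
\[
a_h=h^{-1}\ \text{on }W,\qquad a_h=1\ \text{on }U,\qquad a_h=h\ \text{on }W'.
\]
Let $w_1,w_2$ be an orthonormal basis of $W'$, and put
\[
zx=b(x,w_1)w_2-b(x,w_2)w_1.
\]
Then $z$ belongs to the Lie algebra of $G$, it satisfies $z^2=0$, and it is unchanged
by rotations of the basis. Let $Z$ be the Killing field $x\mapsto zx$, so that
$(e^{tZ}\varphi)(x)=\varphi(x+tzx)$. We work with the space
\[
\mathcal{D}=Z^{4N}C_0^\infty(X).
\]

\begin{rem}
We have $Za_h=h^{-2}a_hZ$. Thus for $\varphi\in\mathcal{D}$ the function $a_h\varphi$
oscillates at frequency about $h^{-2}$ along $Z$. Both $Z$ and $a_h$ commute with $P$,
so this localization adds no error to the eigenvalue equation. In particular,
$P\mathcal{D}\subset\mathcal{D}$.
\end{rem}

For $g\in G$, put $|x|_g=(|x|^2+|g^{-1}x|^2)^{1/2}$. The supports of $g\varphi$ and
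$\psi$ can meet only in a ball of this norm. We show that the projection of such a
ball to $W$ is thin.

\begin{lem}\label{lem-thin}
There is $C>0$ with the following property. If $\gamma\in\Gamma$, $0<h\leq1$ and
$g=a_h^{-1}\gamma a_h$, then there is a unit vector $w\in W'$ such that
\[
|b(x,w)|\leq C\bigl(h+s(\gamma)^{-1}\bigr)|x|_g,\qquad x\in V.
\]
\end{lem}

\begin{proof}
Consider the ellipse $\pr\{|x|_g\leq1\}\subset W$. Let $\delta\leq1$ be its minor
semi-axis, and let $y_0$ be a unit vector along that axis. With $w=Jy_0$ we have
$|b(x,w)|=|x\cdot y_0|\leq\delta|x|_g$. It remains to estimate $\delta$. Since
$\delta\leq1$, we may ignore finitely many $\gamma$.

If $E\in\Lambda$ and $b(W,E)=0$, then $W+E$ is isotropic, and so $W\subset E$ by
maximality. This is excluded. As $\Lambda$ is compact, there is $c>0$ such that for
all but finitely many $\gamma$ we can find unit vectors $y\in W$ and $e\in E(\gamma)$
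with $b(y,e)\geq c$.

The ellipse contains $\delta y$, so there is $x$ with $|x|_g\leq1$ and
$\pr\,x=\delta y$. The vector $x'=ha_hx$ satisfies
\[
|x'-\delta y|\leq h,\qquad|\gamma^{-1}x'|=|ha_hg^{-1}x|\leq1.
\]
By \eqref{eq-sing}, we conclude $c\delta-h\leq b(x',e)\leq s(\gamma)^{-1}$.
\end{proof}

Thinness produces cancellation through the next lemma, which is proved in
Appendix~\ref{app-ibp}.

\begin{lem}\label{lem-ibp}
Let $\varphi,\psi\in C_0^\infty(X)$ and let $k\geq0$ be an integer. There is $C>0$
with the following property. If $g\in G$, $\varepsilon>0$ and a unit vector
$w\in W'$ satisfy $|b(x,w)|\leq\varepsilon|x|_g$ for all $x\in V$, then
$|\ip{g\varphi}{Z^k\psi}|\leq C\varepsilon^{k/2}$.
\end{lem}

\begin{lem}\label{lem-overlap}
Let $\varphi,\psi\in\mathcal{D}$. There is $C>0$ such that
\begin{equation}\label{eq-overlap}
|\ip{\gamma a_h\varphi}{a_h\psi}|\leq Cs(\gamma)^{-N},
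\qquad\gamma\in\Gamma,\ 0<h\leq1.
\end{equation}
If $\gamma W\neq W$, then the left hand side tends to zero as $h\to0$.
\end{lem}

\begin{proof}
The inner product equals $\ip{g\varphi}{\psi}$ with $g=a_h^{-1}\gamma a_h$. Let both
functions be supported in $\{|x|\leq R\}$. If the inner product is not zero, there is
$x\in X$ with $|x|\leq R$ and $|g^{-1}x|\leq R$. Then \eqref{eq-proper}, applied to
$\gamma$ and the point $a_hx$, gives
\[
s(\gamma)\leq2\,|a_hx|\,|a_hg^{-1}x|\leq2R^2h^{-2}.
\]
Hence $h+s(\gamma)^{-1}\leq Cs(\gamma)^{-1/2}$. Now \eqref{eq-overlap} follows from
Lemma~\ref{lem-thin} and Lemma~\ref{lem-ibp} with $k=4N$.

Suppose $\gamma W\neq W$. The linear map $T=(1-\pr)\gamma^{-1}\pr$ is then nonzero, so
$Tx\neq0$ for almost every $x\in X$. Since $a_h^{-1}$ does not shorten vectors in
$U\oplus W'$, we have for such $x$
\[
|g^{-1}x|\geq|(1-\pr)\gamma^{-1}a_hx|\geq h^{-1}|Tx|-\norm{\gamma^{-1}}\,|x|\to\infty
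\]
as $h\to0$. Thus $g\varphi\to0$ almost everywhere, and the last assertion follows by
dominated convergence.
\end{proof}

\subsection{Transplanting approximate eigenfunctions}

Let $\Gamma_0$ be the stabilizer of $W$ in $\Gamma$, and let $Y=\Gamma_0\backslash X$.
We write $\Theta_0:C_0^\infty(X)\to C_0^\infty(Y)$ for the sum over $\Gamma_0$.

\begin{lem}\label{lem-transplant}
Suppose that the elements of $\Gamma_0$ commute with $z$ and with all $a_h$, and that
$e^{tZ}\to0$ weakly on $L^2(Y)$ as $|t|\to\infty$. Then every approximate eigenvalue
on $Y$ belongs to $\sigma_\ess(A)$.
\end{lem}

\begin{proof}
Expand $\ip{\Theta a_h\varphi}{\Theta a_h\psi}$ by \eqref{eq-unfold}. The terms with
$\gamma\in\Gamma_0$ do not depend on $h$. The sum of the others tends to zero, by
Lemma~\ref{lem-overlap}, Assumption~\ref{ass-sum} and dominated convergence. Thus
\begin{equation}\label{eq-isometry}
\lim_{h\to0}\ip{\Theta a_h\varphi}{\Theta a_h\psi}_{L^2(M)}
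=\ip{\Theta_0\varphi}{\Theta_0\psi}_{L^2(Y)},\qquad\varphi,\psi\in\mathcal{D}.
\end{equation}

Let $\lambda$ be an approximate eigenvalue on $Y$ and let $\varepsilon>0$. Choose
$u\in C_0^\infty(Y)$ with $\norm{(P-\lambda)u}<\varepsilon\norm u$. We remove the low
frequencies of $u$ by the following function of $Z$:
\[
B_R=1-\frac1R\int_0^Re^{tZ}\,dt=-Z\int_0^R\Bigl(1-\frac tR\Bigr)e^{tZ}\,dt.
\]
By the mean ergodic theorem, $B_R\to1$ strongly on $L^2(Y)$ as $R\to\infty$. Since
$B_R$ commutes with $P$, the function $B_R^{4N}u$ satisfies the same strict
inequality as $u$ when $R$ is large. It belongs to
$Z^{4N}C_0^\infty(Y)=\Theta_0\mathcal{D}$. So we may suppose $u=\Theta_0\varphi$ with
$\varphi\in\mathcal{D}$.

Fix an integer $d\geq1$, and put $\varphi_\mu=e^{\mu tZ}\varphi\in\mathcal{D}$ for
$\mu=1,\dots,d$. As $t\to\infty$, the Gram matrices of the families
$(\Theta_0\varphi_\mu)$ and $((P-\lambda)\Theta_0\varphi_\mu)$ tend to the scalar
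matrices $\norm u^2$ and $\norm{(P-\lambda)u}^2$. We have
\[
(P-\lambda)\Theta a_h\varphi_\mu=\Theta a_h(P-\lambda)\varphi_\mu,
\qquad(P-\lambda)\varphi_\mu\in\mathcal{D},
\]
so \eqref{eq-isometry} applies to both families. Take first $t$ large and then $h$
small. The functions $\Theta a_h\varphi_\mu$ then span a $d$-dimensional subspace of
$C_0^\infty(M)$ on which $\norm{(P-\lambda)v}\leq\varepsilon\norm v$. It follows that
the spectral projection of $A$ for $[\lambda-\varepsilon,\lambda+\varepsilon]$ has
rank at least $d$. Since $d$ and $\varepsilon$ are arbitrary,
$\lambda\in\sigma_\ess(A)$.
\end{proof}

The dimension enters only through the choice of $W$.

\begin{lem}\label{lem-generic}
Let $\dim X\geq4$, and suppose Assumption~\ref{ass-plane}. Then $W$ can be chosen so
that $\Gamma_0=\Gamma\cap\{\pm I\}$.
\end{lem}

\begin{proof}
The null planes form a compact manifold on which $G$ acts transitively. Those
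contained in no element of $\Lambda$ form a nonempty open subset. By Baire's theorem,
it suffices to show that $\gamma=\pm I$ whenever $\gamma\in G$ fixes every plane in a
nonempty open set $\mathcal{O}$ of null planes.

The nonzero vectors $e$ lying in some plane of $\mathcal{O}$ form an open subset of
the null cone. The null planes through $e$ correspond to the null lines in
$e^\perp/\R e$, so they form a manifold of dimension $\dim V-4\geq1$. Hence $\R e$ is
the intersection of two planes in $\mathcal{O}$, and $e$ is an eigenvector of
$\gamma$. A proper subspace of $V$ meets the null cone in a nowhere dense set, and
$\gamma$ has finitely many eigenspaces. Thus $\gamma$ is a scalar, and $\gamma=\pm I$.
\end{proof}

\subsection{The positive spectrum}

For the opposite inclusion we use finite propagation speed to turn an $L^2$-bound
into an $L^1$-bound, in the manner of \cite{CGT}. Neither assumption is needed here.

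\begin{lem}\label{lem-upper}
$\sigma(A)\subset(-\infty,0]\cup\Sigma$.
\end{lem}

\begin{proof}
Let $\varphi\in\mathcal{C}_{k,l}$, where $k+l$ is even if $-I\in\Gamma$. The
functions $\Theta\varphi$ so obtained span a dense subspace of $L^2(M)$. It therefore
suffices to show that the spectral measure of $\Theta\varphi$ for $A$ is supported in
the closed set $(-\infty,0]\cup\Sigma$.

Let $Q$ be the monic polynomial whose roots are the eigenvalues of $P_{k,l}$ above
$-n^2$. These roots lie in $\Sigma$ by Lemma~\ref{lem-model}. Put
\[
v(t)=\cosh\Bigl(t\sqrt{P_{k,l}+n^2}\Bigr)Q(P)\varphi,\qquad u(t)=\Theta v(t).
\]
The function $Q(P)\varphi\in\mathcal{C}_{k,l}$ has spectral support in
$(-\infty,-n^2]$, so $v(t)$ is bounded in $L^2(X)$. It is supported in
$\{\tau\leq\tau_0+|t|\}$, a set of volume $O(e^{2n|t|})$. By \eqref{eq-unfold} and the
Cauchy--Schwarz inequality,
\begin{equation}\label{eq-growth}
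|\ip{u(t)}{u(0)}|\leq\norm{v(t)}_{L^1(X)}\norm{u(0)}_{L^\infty}\leq Ce^{n|t|}.
\end{equation}

On the other hand, $u(t)$ is a smooth curve in $C_0^\infty(M)$ with $u''=(A+n^2)u$
and $u'(0)=0$. For a bounded interval $I$, the function $1_I(A)u(t)$ solves the same
equation with a bounded operator in place of $A$. Hence it equals
$\cosh(t\sqrt{A+n^2})1_I(A)u(0)$. Let $\mu$ be the spectral measure of $u(0)$.
Letting $I$ increase to $\R$, we obtain
\[
\ip{u(t)}{u(0)}=\int_\R\cosh\bigl(t\sqrt{\lambda+n^2}\bigr)\,d\mu(\lambda)
\]
by monotone convergence, since the integrand is at least $-1$. For $\delta>0$, the
right hand side is at least
\[
\cosh\bigl(t\sqrt{\delta+n^2}\bigr)\mu([\delta,\infty))-\mu(\R).
\]
Comparing with \eqref{eq-growth} as $t\to\infty$, we find $\mu([\delta,\infty))=0$.
Since $u(0)=Q(A)\Theta\varphi$, the spectral measure of $\Theta\varphi$ on
$(0,\infty)$ is carried by the roots of $Q$.
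\end{proof}

\subsection{Proof of Theorem~\ref{thm-main}}

By Lemma~\ref{lem-compact}, we may suppose Assumptions~\ref{ass-sum} and
\ref{ass-plane}. Choose $W$ as in Lemma~\ref{lem-generic}, so that $\Gamma_0$ is
central in $G$. For almost every $x\in X$ we have $zx\neq0$, and then $x+tzx$ leaves
every compact set as $|t|\to\infty$. Hence $e^{tZ}\to0$ weakly on $L^2(Y)$.
Lemmas~\ref{lem-model} and \ref{lem-transplant} give $\Sigma\subset\sigma_\ess(A)$,
and Lemma~\ref{lem-upper} gives $\sigma(A)\subset\Sigma\cup(-n^2,0]$. A positive
element of $\Sigma$ is thus an isolated point of $\sigma(A)$ which lies in the
essential spectrum. It is therefore an eigenvalue of infinite multiplicity. \qed

\section{Proof of Theorem~\ref{thm-three}}\label{sec-three}

We identify $V$ with the space of real $2\times2$ matrices, so that $b(x,x)=\det x$,
$|x|^2=\frac12\operatorname{tr}(x^Tx)$ and $X=\mathrm{SL}_2(\R)$. Here $n=q=1$. The
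group $\Gamma$ consists of the maps $x\mapsto\pm j(\gamma)x\rho(\gamma)^{-1}$, and it
contains $-I$. The operator $P$ is a multiple of the Casimir operator. It acts as
$4\Delta$ on right $\mathrm{SO}(2)$-invariant functions.

\subsection{The essential spectrum}

The singular values of an element of $\Gamma$ are the four numbers
$\norm{j(\gamma)}^{\pm1}\norm{\rho(\gamma)}^{\pm1}$. By \eqref{eq-dom}, the second
largest is at least $c\norm{j(\gamma)}^{1-L}$, so Assumption~\ref{ass-sum} holds. It
also follows that each element of $\Lambda$ consists of all matrices with image in a
given line.

Choose a line $\eta\subset\R^2$ which is fixed by no nontrivial element of
$\rho(\Pi)$. This excludes only countably many lines. The null plane
\[
W=\{x\mid x\eta=0\}
\]
does not belong to $\Lambda$. Its stabilizer $\Gamma_0$ consists of the left
multiplications by $\pm j(\gamma)$, $\gamma\in\ker\rho$. Thus
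\[
Y=j(\ker\rho)\backslash\PSL_2(\R)
\]
is the unit tangent bundle of $S$. We have $W'=\{x\mid x\eta^\perp=0\}$. The map $a_h$
is the right multiplication by a symmetric matrix, and $z$ is the right
multiplication by a nonzero nilpotent matrix. So both commute with $\Gamma_0$. Since
$Y$ has infinite volume, $e^{tZ}\to0$ weakly on $L^2(Y)$ by the Howe--Moore theorem
\cite{HM}. Hence Lemma~\ref{lem-transplant} applies.

As $S$ is complete, $\Delta$ is essentially self-adjoint on $C_0^\infty(S)$. Every
point of $\sigma(4\Delta)$ is therefore an approximate eigenvalue on $Y$, and lies in
$\sigma_\ess(A)$. If $\rho$ is injective, then $S=\HH^2$ and
$\sigma(4\Delta)=(-\infty,-1]$. In general, the top of $\sigma(\Delta)$ is not
isolated in $\sigma(\Delta)$. Otherwise it would have a unique positive normalized
eigenfunction, which would be invariant under the infinite deck group and hence not
square integrable. This proves (ii).

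Let $k\geq2$. By the $L^2$-index theorem \cite{At} and the Riemann--Roch formula, $S$
carries a nonzero square integrable holomorphic $k$-differential. It defines an
$L^2$-eigenfunction of $P$ on $Y$ with eigenvalue $4k(k-1)$, which transforms by a
character under the right action of $\mathrm{SO}(2)$. On functions of this type, $P$
is four times the connection Laplacian of a line bundle over $S$, plus a constant.
It is thus essentially self-adjoint on compactly supported sections. So $4k(k-1)$ is
an approximate eigenvalue on $Y$, and it lies in $\sigma_\ess(A)$. By
Lemma~\ref{lem-upper} there is no other positive spectrum. This proves (i), with
$\ell=2k$.

\subsection{The absolutely continuous spectrum}

We now prove (iii). Put
$\mathsf{n}_t=\bigl(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\bigr)$, and fix
$\gamma_1\in\Pi$ with $m(\gamma_1)=1$.

For $\theta\in\R$, consider $\Delta$ on functions on $\HH^2$ which are multiplied by
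$e^{i\theta m(\gamma)}$ under $j(\gamma)$. For small $\theta$, its largest eigenvalue
$\lambda(\theta)$ is simple and analytic in $\theta$. It vanishes at $\theta=0$, and
it is negative for small $\theta\neq0$. So there is $\theta_0\in(0,\pi)$ such that on
$I=(0,\theta_0)$ we have $\lambda'\neq0$ and
\[
\lambda(\theta)=\nu(\theta)^2-\tfrac14,\qquad0<\nu(\theta)<\tfrac12.
\]
Let $e_\theta$ be an eigenfunction depending smoothly on $\theta$. We regard it as a
function on $\PSL_2(\R)$, normalized in $L^2$ over $j(\Pi)\backslash\PSL_2(\R)$. For
$\beta\in C_0^\infty(I)$, define
\[
f_\beta=\int\beta(\theta)e_\theta\,d\theta\in C^\infty(Y),\qquad
u_\beta(x)=\sum_{k\in\Z}f_\beta\bigl(j(\gamma_1)^kx\,\mathsf{n}_{-k}\bigr).
\]

Let $F$ be a compact fundamental set for $j(\Pi)$. Integrating by parts in $\theta$,
we see that $f_\beta$ and its left invariant derivatives decay on $j(\gamma)F$ faster
than any power of $|m(\gamma)|$. For $x$ in a compact set, $x\,\mathsf{n}_{-k}$ lies
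in some $j(\gamma)F$ with $m(\gamma)=O(\log|k|)$, and
$\mathrm{Ad}(\mathsf{n}_k)=O(k^2)$. Hence the series for $u_\beta$ converges
absolutely and locally uniformly with all derivatives. Its sum is invariant under the
action defining $M$. Thus
\begin{equation}\label{eq-intertwine}
u_\beta\in C^\infty(M),\qquad Pu_\beta=u_{4\lambda\beta}.
\end{equation}

The matrix coefficient of $e_\theta$ under right translations is the spherical
function with eigenvalue $\lambda(\theta)$. Its value at $\mathsf{n}_t$ is the
Legendre function $\phi_\theta(t)=P_{\nu-1/2}(1+t^2/2)$, where $\nu=\nu(\theta)$. We
unfold the integral over $M$ to $Y$ and use Parseval's formula for the cyclic cover
$Y\to j(\Pi)\backslash\PSL_2(\R)$. This gives
\begin{equation}\label{eq-series}
\ip{u_\beta}{u_{\beta'}}=2\pi\sum_{k\in\Z}
\int\beta(\theta)\overline{\beta'(\theta)}\,e^{ik\theta}\phi_\theta(k)\,d\theta .
\end{equation}
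By \cite[\S6.672]{GR}, we have
\[
\phi_\theta(t)=\int_\R e^{-it\kappa}\,H_\theta(\kappa)\,d\kappa,\qquad
H_\theta(\kappa)=\frac{2\cos\pi\nu}{\pi^2}K_\nu(|\kappa|)^2>0,
\]
where $K_\nu$ is the modified Bessel function. The periodization
$\tilde H_\theta(\kappa)=\sum_{l\in\Z}H_\theta(\kappa+2\pi l)$ has integral one over a
period, and it is jointly continuous for $\theta\in I$, $\kappa\notin2\pi\Z$. By
Fej\'er's theorem, the Ces\`aro means of $\sum_ke^{ik\theta}\phi_\theta(k)$ converge
to $2\pi\tilde H_\theta(\theta)$, uniformly on compact subsets of $I$. So
\eqref{eq-series} becomes
\begin{equation}\label{eq-norm}
\ip{u_\beta}{u_{\beta'}}
=4\pi^2\int\beta(\theta)\overline{\beta'(\theta)}\,\tilde H_\theta(\theta)\,d\the\theta .
\end{equation}

By \eqref{eq-intertwine} and \eqref{eq-norm}, the spectral measure of $u_\beta$ for
$A$ has the same moments as the image of
$4\pi^2|\beta|^2\tilde H_\theta(\theta)\,d\theta$ under the map $4\lambda$. The latter
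measure has compact support, so the two are equal. It is absolutely continuous because
$\lambda'\neq0$. Varying $\beta$, we find that the absolutely continuous spectrum
contains $[4\lambda(\theta_0),0]$.

Finally, let $v\in L^2(M)$ satisfy $Pv=cv$ in the sense of distributions. Then $v$ is
orthogonal to $u_{(4\lambda-\bar c)\beta}$ for all $\beta$. The function
$4\lambda-\bar c$ has at most one zero in $I$, so \eqref{eq-norm} shows that $v$ is
orthogonal to every $u_\beta$. Since $u_\beta\neq0$ for $\beta\neq0$, the
eigenfunctions do not span $L^2(M)$. \qed

\appendix

\section{Proof of Lemma~\ref{lem-compact}}\label{app-compact}

We use two known results. The first is the theorem of Kassel and Tholozan \cite{KT}.
Let a discrete subgroup of a connected real reductive linear group $G_0$ act properly
discontinuously and cocompactly on $G_0/H$, with $H$ reductive. Then it is
quasi-isometrically embedded in $G_0$, and the action is sharp. The latter means that
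the Cartan projection $\mu$ satisfies
\[
\mathrm{dist}(\mu(\gamma),\mu(H))\geq c|\mu(\gamma)|-C
\]
with some $c,C>0$. We apply this with $G_0$ the identity component of $G$, to the
finite index subgroup $\Gamma\cap G_0$. For $X=G_0/H$, the left hand side is a
positive multiple of $\log s(\gamma)$. Writing $|\gamma|$ for the word length, we
obtain
\begin{equation}\label{eq-anosov}
s(\gamma)\geq c\,e^{c|\gamma|},\qquad\gamma\in\Gamma,
\end{equation}
with a new $c>0$. This implies Assumption~\ref{ass-sum}.

The $(q+2)$-th singular value of an element of $G$ is at most one. So
\eqref{eq-anosov} gives a gap between the $(q+1)$-th and $(q+2)$-th singular values
which is exponential in the word length. The second result, due to
Kapovich--Leeb--Porti \cite{KLP} (see also \cite[\S\S3--4]{BPS}), states that such a
group is Anosov. Namely, $\Gamma$ is word hyperbolic, and there are subspaces
$\xi(y)\subset\xi^*(y)$ of $V$, depending continuously on $y\in\partial\Gamma$, with
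the following properties: $\xi(y)\oplus\xi^*(y')=V$ for $y\neq y'$, and
$E(\gamma)\to\xi(y)$ as $\gamma\to y$. Thus $\Lambda=\xi(\partial\Gamma)$, and
distinct elements of $\Lambda$ intersect trivially.

Take $E\in\Lambda$ and $e\in E\setminus\{0\}$. The form induced on $e^\perp/\R e$ is
nondegenerate and indefinite, so its null vectors span this space. Hence there is a
null plane $W\ni e$ with $W\not\subset E$. No other element of $\Lambda$ contains $e$,
so $W$ is as required in Assumption~\ref{ass-plane}. \qed

\begin{rem}
For a discrete group $\Gamma\subset\mathrm{U}(1,n)$, cocompact or not, neither result
is needed. Here $s(\gamma)=\norm\gamma$, which gives Assumption~\ref{ass-sum}. The
elements of $\Lambda$ are complex lines, so distinct ones intersect trivially.
\end{rem}

\section{Proof of Lemma~\ref{lem-ibp}}\label{app-ibp}

We may suppose $\varepsilon\leq1$. Choose $\chi\in C_0^\infty((0,\infty))$ with
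$\int|\chi(r)|^2r^{p+q}\,dr=1$, and extend $\varphi$ to $V$ by
$\Phi(rx)=\chi(r)\varphi(x)$ for $r>0$, $x\in X$, and by zero elsewhere. This
extension maps $C_0^\infty(X)$ to $C_0^\infty(V)$, preserves inner products, and
commutes with $G$ and $Z$. So we may work with $\Phi,\Psi\in C_0^\infty(V)$.

For $v\in V$, let $L_v^0$ be the multiplication by $b(\cdot,v)$, and let $L_v^1$ be
the derivative in the direction $v$. Operators with the same upper index commute, and
\[
[L^1_v,L^0_{v'}]=b(v,v'),\qquad(L_v^\alpha)^*=(-1)^\alpha L_v^\alpha,\qquad
L^\alpha_{gv}\,g=g\,L^\alpha_v.
\]
Rotate the basis of $W'$ so that $w_1=w$. Then $Z=L^0_wL^1_{w_2}-L^1_wL^0_{w_2}$, and
the four factors commute because $W'$ is isotropic. Hence $Z^k\Psi$ is a sum of $2^k$
terms $L_w^{\alpha_1}\cdots L_w^{\alpha_k}\Psi'$, where $\Psi'$ stays in a bounded
subset of $C_0^\infty(V)$ as $w$ varies. It suffices to prove
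\begin{equation}\label{eq-claim}
\bigl|\ip{g\Phi}{L_w^{\alpha_1}\cdots L_w^{\alpha_k}\Psi}\bigr|\leq C\varepsilon^{k/2},
\end{equation}
uniformly for $\Phi$ and $\Psi$ in bounded subsets of $C_0^\infty(V)$.

By the hypothesis and the Riesz representation theorem, there is $\xi\in V$ with
$|\xi|_g\leq\varepsilon$ and $b(x,w)=x\cdot\xi+g^{-1}x\cdot g^{-1}\xi$ for all $x$.
With $y=J\xi$ and $y'=Jg^{-1}\xi$, this reads
\[
w=y+gy',\qquad|y|\leq\varepsilon,\quad|y'|\leq\varepsilon.
\]

We prove \eqref{eq-claim} by induction on $k$. For $k=0$ it is the Cauchy--Schwarz
inequality. For $k\geq1$, split the first factor as
$L_w^{\alpha_1}=L_{gy'}^{\alpha_1}+L_y^{\alpha_1}$.

Move $L_{gy'}^{\alpha_1}$ to the other side of the inner product. This replaces $\Phi$
by $\pm L_{y'}^{\alpha_1}\Phi$, which is $\varepsilon$ times an element of a bounded
set. By induction, this term is $O(\varepsilon\cdot\varepsilon^{(k-1)/2})$.

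Commute $L_y^{\alpha_1}$ to the right until it acts on $\Psi$. The resulting term is
again $O(\varepsilon\cdot\varepsilon^{(k-1)/2})$. There are at most $k-1$ nonzero
commutator terms. Each is $\pm b(y,w)=O(\varepsilon)$ times an inner product as in
\eqref{eq-claim} with $k-2$ factors, and so it is
$O(\varepsilon\cdot\varepsilon^{(k-2)/2})$. This proves \eqref{eq-claim}. \qed

\end{document}
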